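# The communication complexity of two-party convex optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two parties each hold a convex 1-Lipschitz function on the unit ball of $\mathbb R^d$ and want to minimize the sum to accuracy $\varepsilon$. We prove that the randomized communication complexity of this task is
$$d\cdot\min\{1/\varepsilon,\ d\log(1/\varepsilon)\}$$
bits, up to factors polylogarithmic in $d$ alone. The lower bound places no restriction on the messages, the number of rounds or the local computation. Up to these factors, it closes the gap left by Tsitsiklis and Luo in 1987 and shows that the $O(1/k)$ rate of smoothing-based decomposition is optimal among all methods that exchange vector-sized messages. We also prove that quadratics with condition number $\kappa$ require $\Omega(d\min\{d,\sqrt\kappa\})$ bits. These results give the assumption-free multi-round lower bounds that Arjevani and Shamir asked for.

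## 1. Introduction

Decomposition methods solve a separable convex program by letting subsystems solve local problems and exchange prices. Tran Dinh, Savorgnan and Diehl [1] gave such a method with error $O(1/k)$ after $k$ iterations, each of which exchanges a constant number of vectors. Could some other way of coordinating the subsystems do better?

We answer this for the simplest coupling constraint, $x_1=x_2$. Alice knows $f_1$ and Bob knows $f_2$, both convex and 1-Lipschitz on the unit ball of $\mathbb R^d$. They share random coins and may perform arbitrary measurable local computations. With probability at least $2/3$ they must output a point $z$ of the ball with
$$f_1(z)+f_2(z)\le\min(f_1+f_2)+\varepsilon .$$
Let $R(d,\varepsilon)$ be the least worst-case number of bits they must exchange. We take the output to be a function of the transcript and the coins. If only one party knows the output, announcing a rounded copy costs $O(d\log(1/\varepsilon))$ bits, which does not affect our results.

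### Previous results

Tsitsiklis and Luo [2] introduced this problem. They proved a lower bound of order $d\log(1/\varepsilon)$, the length of the output, and an upper bound quadratic in $d$ up to logarithms. The best upper bounds we know are $O(d^2\log d\,\log(d/\varepsilon))$, by cutting planes [3], and $O((d/\varepsilon)\log(1/\varepsilon))$, by smoothing (see Section 7). To our knowledge, no lower bound beyond the output length was known for unrestricted protocols.

Stronger bounds were known in restricted models or for different tasks.

* Arjevani and Shamir [4] proved round lower bounds $\Omega(1/\varepsilon)$, $\Omega(1/\sqrt\varepsilon)$ and $\Omega(\sqrt\kappa\log(1/\varepsilon))$ for Lipschitz, smooth, and smooth strongly convex functions. They assume that the iterates lie in certain linear spans, and they pose assumption-free multi-round bounds as an open problem. Recent work such as [5] also uses a span assumption.
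* Quadratic bounds hold for one-way communication [4, 6]. There are also lower bounds for proximal, matrix-vector and bit oracles [7, 8, 9, 10].
* The $\Omega(d^2)$ bounds for linear systems and regression in [3] concern exact solutions or multiplicative error. There the output itself has $\Omega(d^2)$ bits.
* Alistarh and Korhonen [11] extended the output-length bound to many machines. They note that capturing the condition number requires new ideas.

One obstacle is that near-optimality has a certificate of $O(d\log(1/\varepsilon))$ bits, namely a primal-dual pair. A better lower bound must therefore separate finding a solution from verifying one.

### New results

**Theorem 1.** There are absolute constants $c,K,d_0,\varepsilon_0>0$ such that the following hold for $d\ge d_0$ and $0<\varepsilon\le\varepsilon_0$.

(a) If $\varepsilon\ge1/d$, then
$$c\,\frac d\varepsilon\ \le\ R(d,\varepsilon)\ \le\ K\,\frac d\varepsilon\log\frac1\varepsilon .$$

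(b) If $\varepsilon\le1/d$, then
$$c\,d^2\Big(1+\frac{\log(1/\varepsilon)}{\log^2d}\Big)\ \le\ R(d,\varepsilon)\ \le\ K\,d^2\log d\,\log\frac1\varepsilon .$$

The lower bounds are the new part.

**Theorem 2.** There are absolute constants $c,d_0,\kappa_0,\varepsilon_0>0$ such that the following holds for $d\ge d_0$ and $\kappa\ge\kappa_0$. Let $f_1,f_2$ range over quadratics on $\mathbb R^d$ with $I/\kappa\preceq\nabla^2f_i\preceq I$ and $|\nabla f_i(0)|\le1$ whose sum has its minimizer $z^*$ in the unit ball. Finding $z$ with $|z-z^*|\le\varepsilon_0$, with probability $2/3$, requires at least $c\,d\min\{d,\sqrt\kappa\}$ bits.

Three consequences follow directly.

1. *Smooth objectives.* Taking $\kappa=\varepsilon_0^2/\varepsilon$ shows that objective error $\varepsilon$ for 1-smooth convex functions requires $\Omega(d\min\{d,\varepsilon^{-1/2}\})$ bits.
2. *Rounds.* With $d\,\mathrm{polylog}(d)$ bits per round, the three classes need $\min\{d,1/\varepsilon\}$, $\min\{d,\varepsilon^{-1/2}\}$ and $\min\{d,\sqrt\kappa\}$ rounds, up to $\mathrm{polylog}(d)$ factors. In particular, the $1/k$ rate of [1] is optimal up to such factors until $k$ nearly reaches $d$. We do not recover the extra factor $\log(1/\varepsilon)$ that [4] obtains for strongly convex functions under the span assumption.
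3. *Streaming.* Each $f_i$ in Theorem 2 is a least-squares objective with $d$ rows. A $p$-pass row-streaming algorithm for this problem with $s$ bits of memory must therefore have $ps=\Omega(d\min\{d,\sqrt\kappa\})$.

### Method

We use ridge regression with a Gaussian matrix $M=XY$, where Alice holds $X$ and Bob holds $Y$. The norm of the solution is governed by the smallest singular values of $M$. This part of the Wishart spectrum was used for query lower bounds in [8].

We construct an explicit polynomial $\Phi(M)$ that has constant correlation with the squared norm of the solution. It is built from determinants of order at least $n/2$, and this forces its mean to be exponentially small on every rectangle of measure at least $e^{-n^2}$, after a norm truncation. A direct sum then gives the dependence on $\varepsilon$ and $\kappa$. For very small $\varepsilon$, we hide $X$ and $Y$ in the low-order digits of two further matrix products.

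### Conventions

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for the $L^p$ norm. Standard complex Gaussians have $\mathbb E|g|^2=1$. The letters $c,K$ denote positive absolute constants that may change from line to line.

We use the rectangle property of protocols: once the coins are fixed, the inputs producing a given transcript form a product set. Hence independent inputs remain independent given the transcript and the coins.

## 2. The hard problem

Let $m=Bn$, where the integer $B$ is a large constant fixed in Section 3. Take the following independent random objects:

* $X\in\mathbb C^{n\times m}$, Haar distributed with $XX^*=I$;
* $Y\in\mathbb C^{m\times n}$ and $b\in\mathbb C^n$, both standard Gaussian.

Then $M=XY$ is an $n\times n$ standard Gaussian matrix. The usual Gaussian norm bound gives $\Pr(\|Y\|>3\sqrt m)\le e^{-cn}$ for large $n$. Put
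$$H=M^*M,\qquad u^\star=(I+nH)^{-1}b,\qquad S=|u^\star| .$$

Call a random variable $W$ **$\delta$-weak** if two conditions hold. First, given $W$, the matrices $X$ and $Y$ are independent, with densities $\alpha_W$ and $\beta_W$ relative to their original laws. Second,
$$\Pr\big(\alpha_W(X)>e^{n^2}\big)\le\delta,\qquad \Pr\big(\beta_W(Y)>e^{n^2}\big)\le\delta .$$

All our lower bounds come from the following statement.

**Theorem 3.** There are absolute constants $B,\delta,n_0>0$ such that for $n\ge n_0$, every $\delta$-weak $W$ and every function $\hat S$ of $W$ satisfy $\Pr(|\hat S-S|>\delta)>\delta$.

The eigenvalues $x_1,\dots,x_n$ of $H$ have density proportional to $\Delta(x)^2e^{-\sum x_l}$, where $\Delta$ is the Vandermonde determinant [12].

**Lemma 4.** The variable $Q=|u^\star|^2+n|Mu^\star|^2$ satisfies $\mathbb EQ\le1$ and $\mathbb EQ^4\le72$.

*Proof.* Let $T=\sum_l(1+nx_l)^{-1}$ and $\varphi(x)=nx/(1+nx)$. Then
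$$\sum_l\varphi'(x_l)+\sum_{l\ne l'}\frac{\varphi(x_l)-\varphi(x_{l'})}{x_l-x_{l'}}=nT^2 .$$
Since $\varphi(0)=0$, the function $\sum_l\partial_l\big(\varphi(x_l)T^k\Delta^2e^{-\sum x}\big)$ integrates to zero. Therefore
$$n\,\mathbb ET^{k+2}=\mathbb E\,T^k\sum_l\varphi(x_l)+k\,\mathbb E\,T^{k-1}\sum_l\frac{n\varphi(x_l)}{(1+nx_l)^2}\le n(k+1)\,\mathbb ET^k .$$
So $\mathbb ET^2\le1$ and $\mathbb ET^4\le3$.

Now $Q=b^*(I+nH)^{-1}b=\sum_l\zeta_l/(1+nx_l)$, where the $\zeta_l$ are standard exponentials independent of $H$. Thus $\mathbb EQ=\mathbb ET\le 1$, and Minkowski's inequality gives $\mathbb EQ^4\le24\,\mathbb ET^4\le72$. ∎

Let $L_p$ be the Laguerre polynomials with $L_p(0)=1$. They are orthonormal for $e^{-x}dx$ on $(0,\infty)$. Let $D_0=\det[L_p(x_l)]_{0\le p<n,\,1\le l\le n}$. For $j<n\le i$, let $D_{ij}$ be the same determinant with $L_j$ replaced by $L_i$. Define
$$\Phi_{ij}(M)=\frac{D_{ij}}{D_0},\qquad \mathcal I=\{(i,j): n\le i\le 9n/8,\ 0\le j\le n/2\},\qquad \Phi=|\mathcal I|^{-1/2}\sum_{(i,j)\in\mathcal I}\Phi_{ij}.$$
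For large $n$ we have $n^2/16\le|\mathcal I|\le n^2$.

**Lemma 5.** $\|\Phi\|_2=1$ and $\mathbb E[S^2\Phi]\ge e^{-3}/4>0.012$.

*Proof.* The eigenvalue density equals $D_0^2e^{-\sum x_l}/n!$. Andréief's identity says that
$$\frac1{n!}\int\det[\psi_p(x_l)]\det[\chi_q(x_l)]\prod_ld\mu(x_l)=\det\Big[\int\psi_p\chi_q\,d\mu\Big].$$
It shows that the $\Phi_{ij}$ are orthonormal.

Let $g(x)=(1+nx)^{-2}$, so that $\mathbb E[S^2\mid M]=\sum_lg(x_l)$. Apply the identity with $d\mu=(1+tg)e^{-x}dx$ and differentiate at $t=0$. This gives
$$\mathbb E[S^2\Phi_{ij}]=\int_0^\infty gL_iL_je^{-x}dx .$$

The multiplication formula $L_i(px)=\sum_r\binom ir p^r(1-p)^{i-r}L_r(x)$, with $p=1/(1+y)$ and $y>0$, gives
$$\int_0^\infty L_iL_je^{-(1+y)x}dx=p\sum_r\binom ir\binom jr p^{2r}(1-p)^{i+j-2r}\ge\frac{y^{i+j}}{(1+y)^{i+j+1}} .$$
We have $g(x)=\int_0^\infty te^{-t}e^{-ntx}dt$ and $i+j+1\le2n$. Hence
$$\mathbb E[S^2\Phi_{ij}]\ge\frac1n\int_1^\infty e^{-t}\Big(\frac{nt}{1+nt}\Big)^{2n}dt\ge\frac{e^{-3}}n .$$
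Summing over $\mathcal I$ proves the lemma. ∎

## 3. The polynomial Φ is unbiased on large rectangles

In this section the constants $K$ do not depend on $B$.

**Proposition 6.** Let $B$ be a sufficiently large constant and $n\ge16$. Let $\alpha(X)$ and $\beta(Y)$ take values in $[0,e^{n^2}]$, with $\mathbb E\alpha\le1$ and $\mathbb E\beta\le1$. Suppose that $\beta(Y)=0$ whenever $\|Y\|>3\sqrt m$. Then
$$\big|\mathbb E[\alpha(X)\beta(Y)\Phi_{ij}(XY)]\big|\le2^{-n}\qquad\text{for all }(i,j)\in\mathcal I .$$

We first need moment bounds in the exterior power $\Lambda^k\mathbb C^m$. Part (a) below uses the standard argument for integer moments of coherent states (see [13]).

**Lemma 7.** Let $k\le n$ and $t\in\Lambda^k\mathbb C^m$. Let $\omega,\omega'$ be independent wedge products of $k$ independent standard Gaussian vectors. Let $\xi$ be the wedge product of a Haar orthonormal $k$-frame. Then:

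(a) $\|\langle t,\omega\rangle\|_{2n}\le(2n)^{k/2}|t|$.

(b) $\|\langle t,\xi\rangle\|_{2n}\le(4/B)^{k/2}|t|$.

(c) $\|\langle\omega',T\omega\rangle\|_{2n}\le(2n)^k|T|$ for every operator $T$ on $\Lambda^k\mathbb C^m$.

*Proof.* (a) Let $e$ be the wedge product of the first $k$ coordinate vectors. The positive operator $\Gamma=\mathbb E[\omega^{\otimes n}(\omega^{\otimes n})^*]$ commutes with $U(m)$. Its range lies in the span of the $U(m)$-orbit of $e^{\otimes n}$. This span is irreducible, because $e^{\otimes n}$ is a highest weight vector. By Schur's lemma, $\Gamma$ is a multiple of the orthogonal projection onto it.

For a $k\times k$ standard Gaussian matrix $G_k$ we therefore get
$$\|\Gamma\|=\mathbb E|\langle e,\omega\rangle|^{2n}=\mathbb E|\det G_k|^{2n}=\prod_{l=1}^kl(l+1)\cdots(l+n-1)\le(2n)^{kn}.$$
Evaluating $\Gamma$ at $t^{\otimes n}$ proves (a).

(b) We can write $\omega=|\omega|\xi$ with the two factors independent. Here $|\omega|^2$ is a product of independent Gamma variables of shapes $m,\dots,m-k+1$. So $\||\omega|\|_{2n}\ge(m/2)^{k/2}$, and (b) follows from (a).

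(c) Apply (a) to $\omega'$ with $\omega$ fixed. If $t_l$ are the rows of $T$, Minkowski's inequality and (a) give
$$\||T\omega|\|_{2n}^2\le\sum_l\|\langle t_l,\omega\rangle\|_{2n}^2\le(2n)^k|T|^2 .$$ ∎

*Proof of Proposition 6.* Write $s_\lambda$, $e_k$ and $h_r$ for the Schur, elementary and complete symmetric polynomials. We evaluate them on a matrix through its eigenvalues, so they are polynomials in its entries.

**Step 1: decoupling.** Let $\lambda$ be the hook partition $(i-n+1,1^{n-j-1})$. Its exponents $\lambda_l+n-l$ are the numbers $0,\dots,n-1$ with $j$ replaced by $i$. Let $\mathcal L=\sum_{p,q}\partial^2/\partial M_{pq}\partial\overline M_{pq}$. We claim that
$$\Phi_{ij}=\pm\frac{j!}{i!}\,e^{-\mathcal L}s_\lambda(M^*M).\tag{1}$$

This is a known formula for multivariate Laguerre polynomials [14], and we recall its proof. On symmetric functions of the eigenvalues,
$$\mathcal Lf=\Delta^{-2}\sum_l\partial_l(x_l\Delta^2\partial_lf).$$
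Put $\mathcal D=\sum_l\partial_lx_l\partial_l$. Then $\mathcal D\Delta=0$, because it is antisymmetric and has lower degree than $\Delta$. Hence $\mathcal Lf=\Delta^{-1}\mathcal D(\Delta f)$. Formula (1) now follows from $e^{-\partial x\partial}x^p=(-1)^pp!\,L_p(x)$ and the expression of $s_\lambda$ as a ratio of determinants.

For any polynomial $p$ and a standard Gaussian matrix $G'$,
$$e^{-\mathcal L}p(M,\overline M)=\mathbb E_{G'}\,p\big(M+G',\overline{M-G'}\big).$$
To see this, expand the scalar identity $\mathbb Ee^{sg-t\bar g}=e^{-st}$ in powers of $s$ and $t$.

Take $G'=XG$, where $G$ is an independent copy of $Y$. Put $P=X^*X$ and $Y_\pm=Y\pm G$. Then
$$\Phi_{ij}(XY)=\pm\frac{j!}{i!}\,\mathbb E_G\,s_\lambda(Y_-^*PY_+).\tag{2}$$
Before weighting by $\beta$, the matrices $Y_+$ and $Y_-$ are independent Gaussians with entries of variance 2.

We use two standard identities, in which $v$ is a uniform unit vector of $\mathbb C^n$:
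$$s_\lambda=\sum_{t=0}^{i-n}(-1)^te_{n-j+t}\,h_{i-n-t},\qquad h_r(A)=\binom{n+r-1}{r}\mathbb E_v(v^*Av)^r .\tag{3}$$
Every nonzero term $e_kh_r$ in (3) has $n/2\le k\le n$, $r\le n/8$ and $k+r=i-j$. Fix such $k,r$ and a unit vector $v$. Put $y_\pm=Y_\pm v$ and
$$\Psi(Y_+,Y_-)=\mathbb E_X\big[\alpha(X)\,e_k(Y_-^*PY_+)\,(y_-^*Py_+)^r\big].$$
It suffices to bound $\mathbb E[\beta|\Psi|]$.

**Step 2: Alice's side.** Define
$$T=\mathbb E_X\big[\alpha(X)(y_-^*Py_+)^r\,\Lambda^kP\big].$$
This operator depends on $Y_\pm$ only through $y_\pm$. We have $\Lambda^kP=\sum_I\xi_I\xi_I^*$, where $I$ runs over the $k$-subsets of $[n]$ and $\xi_I$ is the wedge product of the corresponding columns of $X^*$.

Let $X'$ be an independent copy of $X$. The term of $T$ indexed by $I$ has squared Frobenius norm at most
$$(|y_+||y_-|)^{2r}\;\mathbb E\big[\alpha(X)\alpha(X')|\langle\xi_I',\xi_I\rangle|^2\big].$$
For fixed $X'$, Hölder's inequality and Lemma 7(b) give
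$$\mathbb E_X\big[\alpha|\langle\xi'_I,\xi_I\rangle|^2\big]\le\Big(\mathbb E_X\big[\alpha|\langle\xi'_I,\xi_I\rangle|^{2n}\big]\Big)^{1/n}\le e^n(4/B)^k .$$
Summing over at most $2^n$ sets $I$, we obtain
$$|T|\le K^nB^{-k/2}(|y_+||y_-|)^r .\tag{4}$$

**Step 3: Bob's side.** Use an orthonormal basis of $\mathbb C^n$ whose first vector is $v$. Let $\omega_J^\pm$ be the wedge product of the columns of $Y_\pm$ indexed by $J$. By Cauchy–Binet,
$$\Psi=\sum_{|J|=k}\langle\omega_J^-,T\omega_J^+\rangle .$$

Condition on $y_\pm$, which fixes $T$. If $1\notin J$, Lemma 7(c) bounds the conditional $L^{2n}$ norm of the term by $(4n)^k|T|$. If $1\in J$, absorb the maps $y_\pm\wedge(\cdot)$ into $T$. These maps have operator norms at most $|y_\pm|$, so the bound becomes $(4n)^{k-1}|y_+||y_-||T|$.

Put $\Theta=(n+|y_+||y_-|)^{r+1}$. Together with (4), these bounds give
$$\|\Psi/\Theta\|_{2n}\le K^nn^{k-1}B^{-k/2}.$$

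On the support of $\beta$ we have $|y_+||y_-|\le|Yv|^2+|Gv|^2\le9m+|Gv|^2$. The variable $|Gv|^2$ is Gamma of shape $m$ and independent of $Y$. Its $L^{2r+2}$ norm is at most $2m$. Therefore $(\mathbb E\beta\Theta^2)^{1/2}\le(12m)^{r+1}$. Hölder's inequality and $\beta\le e^{n^2}$ now yield
$$\mathbb E[\beta|\Psi|]\le(\mathbb E\beta\Theta^2)^{1/2}\big(\mathbb E\beta|\Psi/\Theta|^{2n}\big)^{1/(2n)}\le K^nn^{k+r}B^{r+1-k/2}.\tag{5}$$

**Step 4: conclusion.** For $n\ge16$ we have $r+1-k/2\le-n/16$. Also $n^{i-j}j!/i!\le n^{i-j}/(i-j)!\le e^n$, and the binomial coefficients in (3) are at most $4^n$. Combining (2), (3) and (5),
$$|\mathbb E[\alpha\beta\Phi_{ij}]|\le K^nB^{-n/16}.$$
Since $K$ does not depend on $B$, we may fix $B\ge(2K)^{16}$. ∎

From now on $B$ is fixed, and constants may depend on it.

## 4. Proof of Theorem 3

Suppose that $\Pr(|\hat S-S|>\delta)\le\delta$. We may assume $\hat S\ge0$. Put $\Upsilon=\min(\hat S,50)^2$. By Lemma 4,
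$$\|S^2-\min(S,50)^2\|_2\le\|S^4\|_2/2500<0.004 .$$
Also $\|\min(S,50)^2-\Upsilon\|_2\le100\delta+2500\sqrt\delta$. Lemma 5 and Cauchy–Schwarz give
$$\mathbb E[\Upsilon\Phi]\ge0.008-100\delta-2500\sqrt\delta .$$

Let $\mathcal E$ be the event that $\alpha_W(X)\le e^{n^2}$, $\beta_W(Y)\le e^{n^2}$ and $\|Y\|\le3\sqrt m$. Given $W$, this is a product event. Proposition 6, applied to the truncated densities, gives $|\mathbb E[\Phi\mathbf 1_{\mathcal E}\mid W]|\le n2^{-n}$. Since $\Upsilon$ is a function of $W$,
$$\mathbb E[\Upsilon\Phi]\le2500\Big(n2^{-n}+\sqrt{2\delta+e^{-cn}}\Big).$$
The two bounds contradict each other when $\delta$ is small and $n$ is large. ∎

From now on $\delta$ is fixed and $n$ is large. Fix also an odd constant $t_0$ with the following property: among $t_0$ independent trials of success probability at least $2/3$, a majority succeed with probability at least $1-\delta/10$.

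## 5. Dependence on the accuracy and the condition number

Take $N$ independent copies $(X_l,Y_l,b_l)$ of the hard problem, with solution norms $S_l$. Put $\bar Y_l=Y_l/\sqrt n$ if $\|Y_l\|\le3\sqrt m$, and $\bar Y_l=0$ otherwise. Alice holds $\mathbf X=\bigoplus X_l$, Bob holds $\mathbf Y=\bigoplus\bar Y_l$, and both know $\mathbf b=(b_l)$. Define
$$\mathbf M=\mathbf{XY},\qquad \bar u=(I+n^2\mathbf M^*\mathbf M)^{-1}\mathbf b .$$

Unless $Y_l$ was truncated, the $l$-th block of $\bar u$ has norm $S_l$. A truncated block equals $b_l$. So Lemma 4 gives $\mathbb E(|\bar u|^2+n^2|\mathbf M\bar u|^2)\le N(1+ne^{-cn})\le2N$. For a suitable constant $K_1$, the event
$$\mathcal G=\{|\bar u|^2+n^2|\mathbf M\bar u|^2\le K_1N,\quad|\mathbf b|^2\le K_1Nn\}$$
therefore has probability at least $1-\delta/10$.

**Lemma 8.** There is a constant $c_1>0$ with the following property. Suppose that for each input in $\mathcal G$ a protocol outputs, with probability at least $2/3$, a vector $\hat u$ with $|\hat u-\bar u|^2\le c_1N$. Then it uses more than $c_1Nn^2$ bits.

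*Proof.* We use the information-theoretic direct sum argument of [15]. Suppose that the protocol uses at most $c_1Nn^2$ bits, and run it $t_0$ times. Let $W$ consist of $\mathbf b$, the coins and the transcripts. Let $\hat S_l$ be the median of $|\hat u_l|$ over the runs.

If a majority of the runs succeed, each median lies between two values from successful runs. In that case $\sum_l(\hat S_l-|\bar u_l|)^2\le t_0c_1N$. Hence
$$\frac1N\sum_l\Pr(|\hat S_l-S_l|>\delta)\le\frac\delta5+\frac{t_0c_1}{\delta^2}+e^{-cn}.$$

Given $W$, the matrices $X_l$ and $Y_l$ are independent. Independence of the copies gives $\sum_lI(X_l;W)\le t_0c_1Nn^2$, and likewise for the $Y_l$.

Let $\alpha_{W,l}$ be the conditional density of $X_l$. The variable $\log\alpha_{W,l}(X_l)$ has mean $I(X_l;W)$, and its negative part has mean at most $1/e$. By Markov's inequality,
$$\frac1N\sum_l\Pr\big(\alpha_{W,l}(X_l)>e^{n^2}\big)\le t_0c_1+n^{-2}.$$
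The same bound holds for the $Y_l$.

For small $c_1$, these three averages sum to less than $\delta$. So some copy $l$ contradicts Theorem 3. ∎

Now consider the following function of $z=(u,w)\in\mathbb C^{Nn}\times\mathbb C^{Nm}$:
$$F(z)=\underbrace{2|\mathbf Xw|^2}_{\text{Alice}}+\underbrace{2|\mathbf Yu-w|^2+n^{-2}|u-\mathbf b|^2}_{\text{Bob}} .\tag{6}$$
Since $\mathbf{XX}^*=I$, the best $w$ for a given $u$ is $\mathbf Yu-\frac12\mathbf X^*\mathbf Mu$. For this $w$,
$$|\mathbf Xw|=|\mathbf Yu-w|=\tfrac12|\mathbf Mu|,\qquad F=|\mathbf Mu|^2+n^{-2}|u-\mathbf b|^2 .$$
So the minimizer $z^*$ has $u$-component $\bar u$. On $\mathcal G$ we have $|z^*|\le\varrho$, where $\varrho=K_2\sqrt N$ for a constant $K_2$.

Given $d\ge2(n+m)$, take $N=\lfloor d/(2(n+m))\rfloor$. Then $z$ fits in $\mathbb R^d$ and $Nn^2\ge c\,dn$. Any unused coordinates receive a fixed quadratic in Theorem 2 and are ignored in Theorem 1. In both reductions the players simply stop if $|\mathbf b|^2>K_1Nn$.

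*Proof of Theorem 2.* Since $\|\mathbf Y\|\le3\sqrt B$, Bob's function in (6) has Hessian between $cn^{-2}I$ and $KI$. Move the term $\frac c4n^{-2}|z|^2$ from his function to Alice's. Rescale $z$ by $\varrho$ and divide both functions by a suitable constant times $\varrho^2$. On $\mathcal G$, the resulting functions satisfy the hypotheses of the theorem whenever $\kappa\ge Kn^2$.

A successful output gives $|\hat u-\bar u|^2\le\varepsilon_0^2\varrho^2$, which is at most $c_1N$ for small $\varepsilon_0$. Apply Lemma 8 with $n=\lfloor c\min\{d,\sqrt\kappa\}\rfloor$. ∎

*Proof that $R(d,\varepsilon)\ge c\,d\min\{d,1/\varepsilon\}$.* Put $\tau=\sqrt{K_1N}/n$. Let $\psi(t)=t^2$ for $0\le t\le\tau$, and $\psi(t)=2\tau t-\tau^2$ for $t>\tau$. Define the convex functions
$$f_1=2\psi(|\mathbf Xw|),\qquad f_2=2\psi(|\mathbf Yu-w|)+n^{-2}|u-\mathbf b|^2 .$$
Both are $K\sqrt N/n$-Lipschitz on the ball of radius $\varrho$.

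On $\mathcal G$, both arguments of $\psi$ are at most $\tau/2$ at $z^*$. So $f=f_1+f_2$ agrees with $F$ near $z^*$, and $z^*$ minimizes $f$. Since $f-n^{-2}|u|^2$ is convex,
$$f(z)-f(z^*)\ge n^{-2}|u-\bar u|^2 .$$

Accuracy $\varepsilon$ for the normalized problem corresponds to accuracy $KN\varepsilon/n$ for $f$. It therefore gives $|\hat u-\bar u|^2\le KNn\varepsilon$. Apply Lemma 8 with $n=\lfloor c\min\{d,1/\varepsilon\}\rfloor$. ∎

This proves the lower bound in Theorem 1(a) and the term $c\,d^2$ in Theorem 1(b).

## 6. High accuracy

We split a matrix into two shares whose product is approximately $\eta$ times that matrix. We then show that $a^2\log_2(1/\eta)$ bits of communication reveal little about a shared $a\times a$ matrix. In this section the shares are real.

### 6.1 Sharing a matrix

Fix $\gamma\in(0,1)$ and let $s=s(\gamma)\ge3$ be a sufficiently large constant. For large $a$, set
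$$D=a^2,\qquad\rho=a^{-s},\qquad q=\Big\lfloor\frac{\gamma a}{6(s+16)\log a}\Big\rfloor,\qquad\ell=2\lceil16D/q\rceil=O_\gamma(a\log a).$$
Let $0<\eta\le a^{-3s}$.

The function $\chi(x)=\big(\frac{\sin(x/4)}{x/4}\big)^4$ is the Fourier transform of a probability measure on $[-1,1]$, and $\int x^2\chi<\infty$. On $\mathbb R^{a\times a}$, let $\nu$ be the probability density proportional to $\prod\chi(a^5Z_{ij})$. Its Fourier transform is supported in the cube $\mathcal C=[-a^5,a^5]^D$. Define also the window
$$\phi(Z)=e^{-\eta^2|Z|^2/2}\prod_{i,j}\chi(\rho Z_{ij}/a).$$

To **share** a matrix $A\in\mathbb R^{a\times a}$ with $|A|\le a$, draw independently:

* $Z$, with density $\phi(Z)\nu(Z-A)/c_A$, where $c_A$ is the normalizing constant;
* $V\in\mathbb R^{\ell\times a}$, Haar distributed with $V^TV=I$;
* $G\in\mathbb R^{a\times\ell}$, standard Gaussian.

The shares are $V$ and $U=\eta ZV^T+G(I-VV^T)$.

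We have $\int|Z|^2\nu=O(a^{-8})$, and $\phi=1-o(1)$ on $\{|Z|\le a+1\}$. Hence $1/2\le c_A\le1$, and
$$UV=\eta Z,\qquad\Pr(|Z-A|>a^{-3})=O(a^{-2}).\tag{7}$$

**Lemma 9.** Suppose that one player holds $U$ and the other holds $V$. Both see a random variable $\Omega$ that is independent of $(Z,U,V)$ and whose law does not depend on $A$. They exchange at most $D\log_2(1/\eta)$ bits, with transcript $\Pi$. Let $P_A$ be the law of $(\Pi,V,\Omega)$. If $a$ is large enough in terms of $\gamma$, there is a probability measure $\bar P$ such that for every $A$ with $|A|\le a$ and every event $E$,
$$P_A(E)\le e^{\gamma D}\bar P(E)+a^{-D}.$$

*Proof.* Put $F_E(Z)=\phi(Z)\Pr(E\mid Z)$, which does not depend on $A$. Fourier inversion gives
$$c_AP_A(E)=(2\pi)^{-D}\int_{\mathcal C}\widehat F_E(\Xi)\,\hat\nu(\Xi)\,e^{i\langle\Xi,A\rangle}d\Xi,\qquad|\widehat F_E|\le\int\phi\le(Ka/\rho)^D .\tag{8}$$
We split the integral according to the $q$-th largest singular value $\sigma_q(\Xi)$.

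**Frequencies far from low rank.** Let $\mathbb E_0$ denote expectation when $U$ is instead standard Gaussian and independent of $V$. Then $UV$ is standard Gaussian and independent of $V$. Conditioning on $UV=\eta Z$ recovers the law of the shares given $Z$. So the Fourier transform of $e^{-\eta^2|Z|^2/2}\Pr(E\mid Z)$ equals
$$(\sqrt{2\pi}/\eta)^D\;\mathbb E_0\big[\mathbf 1_Ee^{-i\langle\Xi,UV\rangle/\eta}\big].\tag{9}$$

For fixed $\Omega$, the event $E$ is a disjoint union of at most $\eta^{-D}$ rectangles in $(U,V)$. Apply Cauchy–Schwarz in $U$ and integrate out $U$. The squared modulus of one rectangle's contribution to the expectation in (9) is then at most
$$\mathbb E\exp\big(-|\Xi(V-V')^T|^2/(2\eta^2)\big),\tag{10}$$
where $V'$ is an independent copy of $V$.

Suppose $\sigma_q(\Xi)\ge\rho$. Then $|\Xi(V-V')^T|^2\ge\rho^2\sum_{j\le q}|v_j-v_j'|^2$ for independent Haar $q$-frames $(v_j)$ and $(v_j')$. Given the preceding vectors, $v_j$ is uniform on the unit sphere of a subspace of dimension at least $\ell/2+2$. Its projection onto $\ell/2$ coordinates of that subspace has density at most $(\ell/2\pi)^{\ell/4}$. Integrating the Gaussian factor against this density contributes at most $(\eta\sqrt\ell/\rho)^{\ell/2}\le\eta^{\ell/4}$ for each $j$.

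Thus (10) is at most $\eta^{q\ell/4}\le\eta^{8D}$, and (9) has modulus at most $(2\pi)^{D/2}\eta^{2D}$.

Multiplication by $\prod\chi(\rho Z_{ij}/a)$ averages the Fourier transform over shifts of norm at most $\rho$. Hence $|\widehat F_E(\Xi)|\le(2\pi)^{D/2}\eta^{2D}$ whenever $\sigma_q(\Xi)>2\rho$. These frequencies contribute at most $(a^5\eta^2)^D\le a^{-3D}$ to (8).

**Frequencies near low rank.** Let $\mathcal S=\{\Xi\in\mathcal C:\sigma_q(\Xi)\le2\rho\}$. Each element of $\mathcal S$ is within $2\rho\sqrt a$ of a product of an $a\times q$ matrix and a $q\times a$ matrix, both of Frobenius norm at most $a^6$. Round the entries of these factors to multiples of $\rho a^{-9}$. This partitions $\mathcal S$ into at most
$$r_0=a^{2(s+16)aq}\le e^{\gamma D/3}$$
pieces, each contained in a ball of radius $\rho a$. Each piece has volume at most $(2\rho a)^D$. By the bound in (8),
$$\int_{\mathcal S}|\widehat F_E|\le r_0(Ka^2)^D\le a^{3D}.$$

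On a piece whose ball has center $\Xi_0$, we have $|\langle\Xi-\Xi_0,A\rangle|\le a^{2-s}$. Replace $e^{i\langle\Xi-\Xi_0,A\rangle}$ by its Taylor polynomial of degree $p=\lceil6D/(s-2)\rceil$. The pointwise error is at most $a^{-6D}$, so the total error is at most $a^{-3D}$. We choose $s$ so large that $\binom{D+p}{p}\le e^{\gamma D/3}$ for large $a$.

We have now shown that
$$|c_AP_A(E)-Q_A(E)|\le2a^{-3D}\quad\text{for all }A\text{ and }E,$$
where $Q_A(E)$ is a linear combination of the functions $e^{i\langle\Xi_0,A\rangle}\times(\text{monomial in }A\text{ of degree at most }p)$, with coefficients depending only on $E$. So the set functions $Q_A$ form a bounded family that spans a space of dimension $r\le e^{2\gamma D/3}$.

**Domination.** We use a barycentric spanner, as in [16]. Choose $Q_{A_1},\dots,Q_{A_r}$ whose determinant in a fixed basis has at least half the supremal modulus. By Cramer's rule, every $Q_A$ is a linear combination of these with coefficients of modulus at most 2. Therefore
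$$P_A(E)\le4\sum_{l=1}^rP_{A_l}(E)+(8r+4)a^{-3D}.$$
Take $\bar P=r^{-1}\sum_lP_{A_l}$. ∎

### 6.2 The reduction

Take one copy $(X,Y,b)$ of the hard problem, and define $\bar Y$ as in Section 5. Put $a=2m$ and $\gamma=1/(8B^2)$, so that $\gamma D=n^2/2$. View $X$ and $\bar Y$ as real matrices and pad them with zeros to size $a\times a$. Their Frobenius norms are at most $a$. Pad $b$ to a vector in $\mathbb R^a$.

Suppose $\varepsilon\le a^{-24s}$ and put $\eta=\varepsilon^{1/8}$. Share the two matrices independently, obtaining $(Z_1,U_1,V_1)$ for $X$ and $(Z_2,U_2,V_2)$ for $\bar Y$. Alice receives $U_1$ and $V_2$, Bob receives $V_1$ and $U_2$, and both know $b$.

With probability $1-o(1)$, all of the following hold: $Y$ is not truncated, each $Z_i$ is within $a^{-3}$ of its secret, $\|U_i\|\le a$, and $|b|^2\le a$. We work on this event. A player who sees that one of the last two conditions fails uses the zero function.

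For $z=(u,w_1,w_2)\in\mathbb R^{a+2\ell}$, define the convex quadratics
$$f_1=|u-b|^2+n^2\eta^{-2}|U_1w_2|^2+\eta^{-4}|w_1-V_2u|^2,\qquad f_2=\eta^{-4}|w_2-\eta^{-1}V_1U_2w_1|^2 .$$
They are $\eta^{-7}$-Lipschitz on the ball of radius $a$. If $d\ge a+2\ell$, a protocol with $R(d,\varepsilon)$ bits minimizes their sum over this ball to accuracy $a\eta$. Let $z$ be a successful output.

**The output determines $S$.** Let $\tilde u$ minimize $J(u)=|u-b|^2+n^2|Z_1Z_2u|^2$. Write
$$r_1=w_1-V_2u,\qquad r_2=w_2-\eta^{-1}V_1U_2w_1 .$$
The point with $u=\tilde u$ and $r_1=r_2=0$ has norm $O(\sqrt a)$ and objective value $J(\tilde u)\le a$. So the output has objective value at most $J(\tilde u)+a\eta$, and its residuals satisfy $|r_i|\le\eta^2\sqrt{a+1}$. By (7),
$$\eta^{-1}U_1w_2=Z_1Z_2u+\eta^{-1}Z_1U_2r_1+\eta^{-1}U_1r_2 .$$
The last two terms have norm $O(a^{3/2}\eta)$. It follows that $J(u)\le J(\tilde u)+O(a^5\eta)$. Strong convexity of $J$ gives $|u-\tilde u|=o(1)$.

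Moreover $\|Z_1Z_2-X\bar Y\|=O(a^{-3})$, so the resolvent identity gives $|\tilde u-u^\star|=O(n^2a^{-3}|b|)=o(1)$. Thus $|u|=S+o(1)$. Repeat the protocol $t_0$ times on the same inputs and take the median of $|u|$. This gives an estimate $\hat S$ with $\Pr(|\hat S-S|>\delta)\le\delta$.

**A short transcript is weak.** Suppose that $t_0R(d,\varepsilon)\le D\log_2(1/\eta)$. Let $W$ consist of the transcripts, the coins, $b$, $V_1$ and $V_2$.

The last four items are jointly independent of $(X,Y)$. Given them, $(X,U_1)$ and $(Y,U_2)$ are independent. By the rectangle property, $X$ and $Y$ are independent given $W$, and they have conditional densities.

Let $P_x$ be the law of $W$ given $X=x$, and let $P_W$ be the law of $W$. Apply Lemma 9 with $\Omega=(U_2,V_2,b,\text{coins})$. It gives a probability measure $\bar P$ with
$$P_x(E)\le e^{n^2/2}\bar P(E)+a^{-D}.$$
By the Lebesgue decomposition and Markov's inequality, there is a set $\mathcal N$ with $P_W(\mathcal N)\le1/n$ outside which $\bar P\le nP_W$.

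We have $\alpha_w(x)=\frac{dP_x}{dP_W}(w)$. So the set $E_x=\{w:\alpha_w(x)>e^{n^2}\}$ has $P_W(E_x)\le e^{-n^2}$. Hence
$$\Pr\big(\alpha_W(X)>e^{n^2}\big)\le P_W(\mathcal N)+\mathbb E\,P_X(E_X\setminus\mathcal N)\le\frac1n+ne^{-n^2/2}+a^{-D}.$$
The same argument applies to $Y$. So $W$ is $\delta$-weak, which contradicts Theorem 3.

We conclude that $R(d,\varepsilon)\ge c\,a^2\log(1/\varepsilon)$. Since $a+2\ell=O(a\log a)$, we may take $n=\lfloor cd/\log d\rfloor$. This gives
$$R(d,\varepsilon)\ge c\,\frac{d^2\log(1/\varepsilon)}{\log^2d}\qquad\text{for }\varepsilon\le d^{-24s}.$$
For $d^{-24s}<\varepsilon\le1/d$, the ratio $\log(1/\varepsilon)/\log^2d$ is bounded, and the bound $c\,d^2$ from Section 5 suffices. This completes the lower bound in Theorem 1(b). ∎

## 7. The upper bounds

Both upper bounds follow from known algorithms.

**Smoothing.** Extend each $f_i$ to a convex 1-Lipschitz function on $\mathbb R^d$. Replace it by its Moreau envelope with parameter $\varepsilon$, as in [17] and as suggested in [4]. The envelope is 1-Lipschitz, $(1/\varepsilon)$-smooth and within $\varepsilon/2$ of $f_i$.

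D'Aspremont [18] showed that Nesterov's method for an $L$-smooth convex function on the unit ball, run with gradient errors of norm $O(\varepsilon)$, has error $O(L/k^2+\varepsilon)$ after $k$ steps. Both players run this method for $O(1/\varepsilon)$ steps. At each step they exchange their gradients rounded to an $\varepsilon$-net of the unit ball, which costs $O(d\log(1/\varepsilon))$ bits. This proves the upper bound in (a).

**Cutting planes.** Suppose that two players each hold a convex subset of a ball of constant radius. Vempala, Wang and Woodruff [3] showed that $O(d^2\log d\,\log(d/\varepsilon))$ bits suffice to minimize a linear function over the intersection, with error $\varepsilon$ in both objective value and distance to the intersection. Apply this to the objective $t_1+t_2$ and the sets
$$\{(z,t_1,t_2):\ |z|\le1,\ |t_1|\le2,\ |t_2|\le2,\ t_i\ge f_i(z)-f_i(0)\},\qquad i=1,2 .$$
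Projecting the resulting $z$ onto the unit ball gives an $O(\varepsilon)$-optimal point. This proves the upper bound in (b). ∎

The same two algorithms show that Theorem 2 is tight up to factors logarithmic in $d$ and $\kappa$.
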